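\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\allowdisplaybreaks

\begin{document}

\title{The random field Ising model on graphs of slow volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 82B44; Secondary 60K35, 05C63}
\keywords{Random field Ising model, Imry--Ma phenomenon, volume growth, effective resistance}

\begin{abstract}
Let $G$ be an infinite connected graph of bounded degree, with no symmetry assumed. We ask when an arbitrarily weak random field destroys the ordered phase of the ferromagnetic Ising model on $G$. For Gaussian fields, there is no order of positive lower density if
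\[
|B(o,r)|=o(r^2\log\log r),
\]
and an example with $|B(o,r)|\asymp r^2\log\log r$ shows that this threshold is exact. We also bound the influence of boundary conditions on a single spin in terms of effective resistance. It follows that the Gibbs state is almost surely unique at every temperature if $|B(o,r)|=o(r^2/\log r)$, or if $G$ has spectral dimension less than two. This holds for Gaussian fields and for all non-constant i.i.d.\ fields. Under uniform hypotheses, satisfied by the Sierpi\'nski carpet graph, the influence decays exponentially.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In what follows, $G=(V,E)$ is an infinite connected simple graph with degrees at most $\Delta$, and $o\in V$ is a fixed vertex. We write $B(x,r)$ for the closed ball in the graph distance $d$. For a finite set $\Lambda\subset V$, let $E(\Lambda)$ be the set of edges with at least one endpoint in $\Lambda$, and $\partial\Lambda$ the set of edges with exactly one.

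Each edge $xy$ carries a deterministic coupling $J_{xy}\in[0,J]$. Given a field $h\in\mathbb R^V$ and a boundary condition $\xi\in\{\pm1\}^V$, the Ising measure in $\Lambda$ at inverse temperature $\beta$ is
\[
\mu^\xi_{\Lambda,h}(\sigma)=\frac1{Z^\xi_{\Lambda}(h)}\exp\Big(\beta\sum_{xy\in E(\Lambda)}J_{xy}\sigma_x\sigma_y+\beta\sum_{x\in\Lambda}h_x\sigma_x\Big),
\qquad \sigma=\xi\ \text{ on }\Lambda^c .
\]
The field is random, with law $\Pp$, and we consider two settings.

\smallskip
\noindent\textbf{(G)} The $h_x$ are independent Gaussian variables with variance $\varepsilon^2>0$ and arbitrary means, and $0<\beta\le\infty$.

\noindent\textbf{(I)} The $h_x$ are i.i.d.\ and not almost surely constant, and $0<\beta<\infty$.

\smallskip
For $\beta=\infty$, the measure $\mu^\xi_{\Lambda,h}$ is the limit as $\beta\to\infty$. Under \textbf{(G)} it is almost surely a point mass, and Gibbs states are to be read as ground states. The influence of the boundary on a vertex $x\in\Lambda$ is
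\[
D_x(\Lambda)=\mu^+_{\Lambda,h}(\sigma_x=1)-\mu^-_{\Lambda,h}(\sigma_x=1)\in[0,1].
\]
By the FKG inequality, $D_x(\Lambda)$ decreases to a limit $D_x$ as $\Lambda\uparrow V$, and the Gibbs state is unique if and only if $D_x=0$ for all $x$; see \cite[Chapter 3]{FV}.

The problem treated here is to find the graphs on which every random field, however weak, removes the phase transition.

On $\mathbb Z^d$ the answer is classical. Imry and Ma \cite{IM} predicted that the transition disappears exactly when $d\le2$. Imbrie \cite{I} and Bricmont and Kupiainen \cite{BK} proved that order survives for $d\ge3$, and Ding and Zhuang \cite{DZ} later found a short proof. Aizenman and Wehr \cite{AW} proved uniqueness for $d=2$. Their theorem was made quantitative in \cite{C,AP}, and exponential decay was obtained by Ding and Xia \cite{DX} and by Aizenman, Harel and Peled \cite{AHP}.

The Aizenman--Wehr argument controls spatial averages of $D_x$, and it reaches a single spin through translation invariance. For Hamiltonians on $\mathbb Z^2$ without this invariance, Dario, Harel and Peled \cite{DHP} bound such averages. On general graphs, decay of the influence is known for strong disorder. Han \cite{H} asks which graphs have exponential decay at weak disorder, and notes that the known examples are integer lattices.

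Our first result concerns spatial averages.

\begin{theorem}\label{thm1}
Assume \textbf{(G)}. If
\begin{equation}\label{vol1}
|B(o,r)|=o(r^2\log\log r)\qquad\text{as }r\to\infty,
\end{equation}
then almost surely
\[
\liminf_{r\to\infty}\frac1{|B(o,r)|}\sum_{x\in B(o,r)}D_x=0 .
\]
\end{theorem}

Condition \eqref{vol1} is sharp. Theorem \ref{thm-ex} gives a graph with $|B(o,r)|\asymp r^2\log\log r$ on which this lower limit is at least $1/2$. On $\mathbb Z^2$ with constant couplings and means, Theorem \ref{thm1} and the ergodic theorem give back the Aizenman--Wehr theorem for Gaussian fields.

On a general graph, Theorem \ref{thm1} does not imply uniqueness, because the influence of the boundary might travel along a set of density zero. Our main result controls a single spin. Put $\cE(v)=\sum_{xy\in E}(v_x-v_y)^2$. For a finite set $\Lambda\ni o$, the effective resistance is defined by
\[
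R(o,\Lambda^c)^{-1}=\min\{\cE(v):\ v_o=0,\ v=1\text{ on }\Lambda^c\}.
\]

\begin{theorem}\label{thm2}
Assume \textbf{(G)} or \textbf{(I)}. There is $c>0$ such that, for every vertex $x$ and every finite set $\Lambda\ni x$,
\begin{equation}\label{main}
\E D_x(\Lambda)\le 4\exp\Big(-c\,\frac{R(x,\Lambda^c)}{\log^2(2|\Lambda|)}\Big).
\end{equation}
Under \textbf{(G)}, $c$ depends only on $\Delta$, $J$ and $\varepsilon$. Under \textbf{(I)}, it depends only on $\Delta$, $J$, $\beta$ and the law of $h_o$.
\end{theorem}

Let $P$ be the transition matrix of the simple random walk on $G$.

\begin{corollary}\label{cor1}
Assume \textbf{(G)} or \textbf{(I)}. The Gibbs state is almost surely unique under either of the following conditions:
\begin{enumerate}
\item[(a)] $|B(o,r)|=o(r^2/\log r)$;
\item[(b)] $\limsup_{t\to\infty}(\log t)^{-2}\sum_{n\le t}P^n(o,o)=\infty$.
\end{enumerate}
\end{corollary}

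Condition (b) involves no bound on the volume. It holds when the spectral dimension is less than two, that is, when $P^{2n}(o,o)\gtrsim n^{-d_s/2}$ for some $d_s<2$.

The next result gives a class of graphs with the property asked for in \cite{H}. Write $\overline V(r)=\sup_x|B(x,r)|$.

\begin{corollary}\label{cor2}
Assume \textbf{(G)} or \textbf{(I)}. Suppose that $\overline V$ is bounded by a polynomial and that
\begin{equation}\label{unif}
(\log r)^{-3}\inf_{x}R(x,B(x,r)^c)\to\infty\qquad\text{as }r\to\infty .
\end{equation}
Then there is $\gamma>0$ such that $\E D_x(B(x,r))\le 2e^{-\gamma r}$ for all $x$ and $r$. The hypotheses hold whenever $\overline V(r)=o(r^2/\log^2r)$.
\end{corollary}

For instance, the planar Sierpi\'nski carpet graph has $\overline V(r)\lesssim r^{\log8/\log3}$. The pure Ising model on it is ordered at low temperature \cite{Ve}. By Corollary \ref{cor2}, an arbitrarily weak random field replaces this order by exponential decay.

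Here $a\lesssim b$ means $a\le Cb$ for a constant $C$, and $a\asymp b$ means $a\lesssim b\lesssim a$.

\begin{remark}
The graph of Theorem \ref{thm-ex} is recurrent. So recurrence does not imply uniqueness, and the exponent $2$ of $r$ in Corollary \ref{cor1}(a) cannot be increased. The logarithmic correction in that corollary is not claimed to be sharp. We do not decide uniqueness in the range between $r^2/\log r$ and $r^2\log\log r$. In particular, Theorem \ref{thm2} does not recover the results of \cite{DX,AHP} on $\mathbb Z^2$.
\end{remark}

We expect the threshold of Theorem \ref{thm1} to govern uniqueness too.

\begin{conjecture}
Under \textbf{(G)} and \eqref{vol1}, the Gibbs state is almost surely unique.
\end{conjecture}

Theorem \ref{thm1} follows by applying the estimate of Aizenman and Wehr, in the form given in \cite{AP}, on independent annuli. For Theorem \ref{thm2} we compare the plus state in the field $h$ with the minus state in a slightly larger field $h'$. We use the two-replica cluster representation of \cite{vdB,S,AHP}. The new step is a linear inequality, free of the temperature, for the probability that a vertex belongs to the boundary cluster (Lemma \ref{lem-rep}). We test it against $e^{-\lambda\varphi}$, where $\varphi$ is a cutoff function and $\lambda\asymp\log|\Lambda|$. This shows that an increment $h'-h$ of size $\lambda|\nabla\varphi|$ outweighs the boundary condition. If $\lambda^2\cE(\varphi)$ is small, the increment barely changes the law of the field. The idea that a small field defeats the boundary layer by layer appears in \cite{BCCP}, for positive deterministic fields on $\mathbb Z^d$. The example combines the Peierls argument of \cite{DZ} with a coarse graining in the manner of \cite{FFS}.

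Section \ref{sec2} contains the proof of Theorem \ref{thm1}. Theorem \ref{thm2} and its corollaries are proved in Section \ref{sec3}, and the example is built in Section \ref{sec4}.

\section{Proof of Theorem \ref{thm1}}\label{sec2}

The following estimate is essentially that of \cite[Section 3]{AP}.

\begin{lemma}\label{lem-AW}
Assume \textbf{(G)}. For every finite nonempty set $W$ and every $\delta>0$,
\[
\Pp\Big(\sum_{x\in W}D_x(W)\le\delta|W|\Big)\ge\frac14e^{-a^2},
\qquad a=\frac{J|\partial W|}{\delta\varepsilon\sqrt{|W|}} .
\]
\end{lemma}

\begin{proof}
The case $\beta=\infty$ follows by a limit, so let $\beta<\infty$. The function $F(h)=\beta^{-1}\log(Z^+_W(h)/Z^-_W(h))$ satisfies $|F|\le2J|\partial W|$ and $\partial F/\partial h_x=2D_x(W)$. Thus the integral of $\sum_{x\in W}D_x(W)$ along any line $t\mapsto h+t\mathbf 1_W$ is at most $2J|\partial W|$.

Write $h=h^\perp+\varepsilon\zeta|W|^{-1/2}\mathbf 1_W$, where $\zeta$ is a standard Gaussian variable independent of $h^\perp$. Given $h^\perp$, the set of $\zeta$ for which $\sum_{x\in W}D_x(W)>\delta|W|$ has length at most $2a$. Its complement therefore has probability at least $\Pp(|\zeta|\ge a)\ge\frac14e^{-a^2}$.
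\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Put $v(r)=|B(o,r)|$ and $b(r)=|\partial B(o,r)|^2/v(r)$. We first find increasing radii $r_k$ such that
\begin{equation}\label{radii}
b(r_k)=o(\log k),\qquad (1+b(r_{k-1}))\,v(r_{k-1})=o(v(r_k)).
\end{equation}

\textbf{Case 1.} $\liminf b(r)<\infty$. Any sufficiently sparse sequence along which $b$ is bounded will do.

\textbf{Case 2.} $b(r)\to\infty$. For large $r$ we have
\[
v(r+1)-v(r)\ge|\partial B(o,r)|/\Delta\ge\sqrt{v(r)},
\]
so $v(r)\gtrsim r^2$. Let $s_k=2^{k^2}$. By the pigeonhole principle there is $r_k\in[s_k,2s_k)$ with
\[
\sqrt{v(r_k+1)}-\sqrt{v(r_k)}\le\sqrt{v(2s_k)}/s_k .
\]
Since $|\partial B(o,r)|\le\Delta(v(r+1)-v(r))$ and $v(r+1)\le(1+\Delta)v(r)$, this gives
\[
b(r_k)\lesssim v(2s_k)/s_k^2=o(\log k).
\]
Moreover $(1+b(r_{k-1}))v(r_{k-1})/v(r_k)\lesssim(s_{k-1}/s_k)^2\log^2k\to0$. This proves \eqref{radii}.

\smallskip
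Let $W_k=B(o,r_k)\setminus B(o,r_{k-1})$. By \eqref{radii}, $|W_k|/v(r_k)\to1$ and $|\partial W_k|^2/|W_k|=o(\log k)$. Fix $\delta>0$. The events
\[
\sum_{x\in W_k}D_x(W_k)\le\delta|W_k|
\]
are independent, and by Lemma \ref{lem-AW} the $k$-th has probability at least $k^{-o(1)}$. By the Borel--Cantelli lemma, infinitely many of them occur almost surely. Since $D_x\le D_x(W_k)$ on $W_k$, the lower limit in the theorem is at most $\delta$, and $\delta$ is arbitrary.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec3}

Under \textbf{(G)}, no constant in this section depends on $\beta$. The statements for $\beta=\infty$ then follow by dominated convergence, and we assume $\beta<\infty$ from now on.

We begin with a construction for fixed fields. Let $W$ be finite, and let $h,h'$ be fields with $f=h'-h\ge0$ on $W$. Sample $\sigma$ from $\mu^+_{W,h}$ and, independently, $\sigma'$ from $\mu^-_{W,h'}$. Put $\cA=\{x:\sigma_x\ne\sigma'_x\}$, so that $\cA\supset W^c$. Mark each edge $xy\in E(W)$ independently with probability $1-e^{-4\beta J_{xy}}$. Call it \emph{open} if it is marked, $x,y\in\cA$ and $\sigma_x=\sigma_y$.

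Let $\cK$ consist of $W^c$ and of all vertices joined to $W^c$ by an open path. Note that $\sigma=1$ and $\sigma'=-1$ on $\cK$. We write $\mathbf P$ and $\mathbf E$ for probability and expectation in this construction, and set
\[
\rho_x=\mathbf P(x\in\cK),\qquad f(C)=\sum_{x\in C}f_x .
\]

\begin{lemma}\label{lem-rep}
\textup{(i)} If $S\subset W$ and $g:\{\pm1\}^S\to[0,1]$ is increasing, then
\[
\mu^+_{W,h}(g)-\mu^-_{W,h'}(g)\le\sum_{x\in S}\rho_x .
\]
If $f=0$, then $D_x(W)=\rho_x$ for all $x\in W$.

\textup{(ii)} For every $U\subset W$,
\begin{equation}\label{flux}
\sum_{x\in U}f_x\rho_x\le2\sum_{x\in U,\ y\notin U,\ x\sim y}J_{xy}\,\rho_y .
\end{equation}
\end{lemma}

\begin{proof}
Condition on $\cA$ and on the common spins outside $\cA$. On $\cA$ we have $\sigma'=-\sigma$, and $\sigma_x\sigma_y+\sigma'_x\sigma'_y=0$ when exactly one of $x,y$ lies in $\cA$. Hence $\sigma$ is an Ising configuration on the graph induced by $\cA$, with couplings $2J_{xy}$, field $-f$, and plus spins on $W^c$. Together with the open edges it forms the Edwards--Sokal coupling \cite{ES} of this model.

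(i) Given also the open edges, the clusters $C\subset\cA\setminus\cK$ receive independent signs. On such a cluster $\sigma=-1$ with probability $e^{\beta f(C)}/(2\cosh\beta f(C))\ge1/2$. So if $S\cap\cK=\emptyset$, the conditional mean of $g(\sigma)-g(\sigma')$ is nonpositive. This gives the inequality. If $f=0$, the signs are symmetric and $\mathbf E(\sigma_x-\sigma'_x)=2\rho_x$.

(ii) Let $\cK_0$ consist of $W^c$ and of the vertices joined to $W^c$ by an open path that does not visit $U$. Condition further on $\cK_0=K_0$. This event concerns the edges inside $K_0$, and it requires all edges from $K_0$ to $V\setminus(K_0\cup U)$ to be closed. Put $H=\cA\setminus K_0$, and let $F$ be the set of edges between $K_0$ and $H\cap U$.

The weight of a closed edge does not depend on the spins. Therefore the conditional law on $H$ and $F$ is the Edwards--Sokal coupling of the Ising model on $H$ with couplings $2J_{xy}$, field $-f$, and a plus boundary condition acting only through $F$.

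Let $Z^\pm(a)$ be the partition function of this model with boundary spin $\pm1$ and field $a$. Put $\cK_1=\cK\setminus K_0$. The random cluster expansion reads
\[
Z^+(\pm f)=\sum_\omega w(\omega)\,e^{\pm\beta f(\cK_1)}\prod_{C}2\cosh\beta f(C).
\]
Here $\omega$ runs over the edge configurations, $C$ runs over the clusters not attached to $K_0$, and $w(\omega)$ does not depend on the field. Consequently the conditional mean of $e^{2\beta f(\cK_1)}$ equals
\[
\frac{Z^+(f)}{Z^+(-f)}=\frac{Z^-(-f)}{Z^+(-f)}\le\exp\Big(4\beta\sum_{xy\in F}J_{xy}\Big).
\]
By Jensen's inequality, the conditional mean of $f(\cK_1)$ is at most $2\sum_{xy\in F}J_{xy}$. Now $\cK\cap U\subset\cK_1$, and every edge of $F$ joins $U$ to $\cK\setminus U$. Taking expectations gives \eqref{flux}.
\end{proof}

Next we raise the random field without changing its law by much.

\begin{lemma}\label{lem-raise}
There is $c_0\in(0,1)$, with the same dependence as $c$ in Theorem \ref{thm2}, for which the following holds. Let $W'\subset W$. Condition on the field outside $W'$, and write $\E'$ for the conditional expectation. Let $q\ge0$ be a function supported in $W'$ with $\sum_x q_x^2\le c_0$. Then there is a random field $h'\ge h$, equal to $h$ outside $W'$, such that the laws of $h$ and $h'$ are within $1/4$ in total variation and
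\begin{equation}\label{raise}
\E'(f_x\rho_x)\ge c_0\,q_x\,\E'\rho_x\qquad\text{for all }x\in W .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Case of (G).} Take $h'=h+\varepsilon q$. The relative entropy is $\frac12\sum q_x^2$. By Pinsker's inequality, $c_0=\min(\varepsilon,1/4)$ works.

\textbf{Case of (I).} Choose intervals $I_1,I_2\subset[-M,M]$ with $\pi_i=\Pp(h_o\in I_i)>0$ and $\inf I_2-\sup I_1=\eta>0$. Independently for each $x\in W'$, proceed as follows. If $h_x\in I_1$, then with probability $q_x$ let $h'_x$ be a fresh sample of the field conditioned to lie in $I_2$. In all other cases let $h'_x=h_x$.

The law of $h'_x$ has density $1-q_x\mathbf 1_{I_1}+q_x(\pi_1/\pi_2)\mathbf 1_{I_2}$ with respect to that of $h_x$. Its $\chi^2$-divergence, and hence its relative entropy, is at most $2q_x^2/\pi_2$. Pinsker's inequality gives the total variation bound if $c_0\le\pi_2/16$.

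For \eqref{raise} we may assume $x\in W'$. Write
\[
\rho_x=\theta_x\,\mathbf P(\sigma_x=1)\,\mathbf P(\sigma'_x=-1),\qquad
\theta_x=\mathbf P(x\in\cK\mid\sigma_x=1,\ \sigma'_x=-1).
\]
The factor $\theta_x$ does not depend on $(h_x,h'_x)$, and $\rho_x\le\theta_x$. With probability $\pi_1q_x$ we have $h_x\in I_1$ and $h'_x\in I_2$. In that case $f_x\ge\eta$ and $\rho_x\ge\kappa_0\theta_x$, where $\kappa_0=(1+e^{2\beta(\Delta J+M)})^{-2}$. Hence
\[
\E'(f_x\rho_x)\ge\eta\kappa_0\pi_1q_x\,\E'\theta_x\ge\eta\kappa_0\pi_1q_x\,\E'\rho_x .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Since $o$ is arbitrary, we may take $x=o$. Put $n=|\Lambda|$ and $R=R(o,\Lambda^c)$. We show that an annulus of resistance of order $\log^2(2n)$ halves the mean influence, and then we cut $\Lambda$ into such annuli.

\medskip
Step 1. Let $o\in\Lambda_1\subset\Lambda_2\subset\Lambda$, and let $S$ be the set of vertices outside $\Lambda_1$ that have a neighbor in $\Lambda_1$. Suppose that $\varphi:V\to[0,1]$ satisfies
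\begin{equation}\label{cutoff}
\varphi=0\text{ on }\Lambda_1\cup S,\qquad\varphi=1\text{ on }\Lambda_2^c,\qquad\cE(\varphi)\le\frac{c_1}{\log^2(2n)} .
\end{equation}
We claim that, if the constant $c_1>0$ is small enough, then
\begin{equation}\label{half}
\E D_o(\Lambda_2)\le\tfrac12\,\E D_o(\Lambda_1).
\end{equation}

Let $\delta=\sqrt{c_0/(2n)}$ and $\lambda=A\log(2n)$. Here the constant $A$ is so large that, for all $n\ge1$,
\begin{equation}\label{choiceA}
2J\Delta n\,e^{1-\lambda}\le c_0\delta/4 .
\end{equation}
For $y\in\Lambda_2$ define
\[
q_y=\frac{4J\lambda}{c_0}\sum_{x\sim y}(\varphi_y-\varphi_x)_++\delta\,\mathbf 1_S(y).
\]
Then $q=0$ on $\Lambda_1$. The two terms have disjoint supports, so
\[
\sum_yq_y^2\le(4J\lambda/c_0)^2\Delta\,\cE(\varphi)+c_0/2 .
\]
We fix $c_1\le\log^22$ so small that \eqref{cutoff} implies $\sum q_y^2\le c_0$, and also $\lambda|\varphi_x-\varphi_y|\le1$ on every edge.

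Apply Lemma \ref{lem-raise} with $W=\Lambda_2$ and $W'=\Lambda_2\setminus\Lambda_1$, and put $u=\E'\rho$. By \eqref{flux} and \eqref{raise},
\[
c_0\sum_{x\in U}q_xu_x\le2J\sum_{x\in U,\ y\notin U,\ x\sim y}u_y\qquad\text{for all }U\subset\Lambda_2 .
\]
Let $\psi=e^{-\lambda\varphi}\mathbf 1_{\Lambda_2}$. Taking $U=\{\psi>t\}$ and integrating over $t>0$, we get
\begin{equation}\label{test}
c_0\sum_{y\in\Lambda_2}q_yu_y\psi_y\le2J\sum_{y\in V}u_y\sum_{x\sim y}(\psi_x-\psi_y)_+ .
\end{equation}
For $y\in\Lambda_2$, the inequality $e^t-1\le2t$ on $[0,1]$ gives
\[
(\psi_x-\psi_y)_+\le2\lambda\psi_y(\varphi_y-\varphi_x)_+ .
\]
So these terms are absorbed by the first part of $q$ on the left of \eqref{test}. For $y\notin\Lambda_2$ and $x\sim y$ we have $\psi_x\le e^{1-\lambda}$, and at most $\Delta n$ such pairs contribute. Since $\psi=1$ on $S$, what remains of \eqref{test} is
\[
c_0\delta\sum_{y\in S}u_y\le2J\Delta n\,e^{1-\lambda}.
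\]
By \eqref{choiceA}, $\sum_{y\in S}u_y\le1/4$.

The function $\xi\mapsto\mu^\xi_{\Lambda_1,h}(\sigma_o=1)$ is increasing and depends only on $\xi|_S$ and $h|_{\Lambda_1}$. Its oscillation is $D_o(\Lambda_1)$. Write it as a constant plus $D_o(\Lambda_1)g(\xi)$, with $g$ increasing and $0\le g\le1$. By the Markov property,
\[
D_o(\Lambda_2)=D_o(\Lambda_1)\big(\mu^+_{\Lambda_2,h}(g)-\mu^-_{\Lambda_2,h}(g)\big).
\]
Lemma \ref{lem-rep}(i) and the total variation bound give, respectively,
\[
\E'\big(\mu^+_{\Lambda_2,h}(g)-\mu^-_{\Lambda_2,h'}(g)\big)\le\tfrac14,\qquad
\E'\big(\mu^-_{\Lambda_2,h'}(g)-\mu^-_{\Lambda_2,h}(g)\big)\le\tfrac14 .
\]
Hence $\E'D_o(\Lambda_2)\le\frac12D_o(\Lambda_1)$, and \eqref{half} follows.

\medskip
Step 2. Let $v$ be the minimizer in the definition of $R$. It takes values in $[0,1]$ and is harmonic in $\Lambda\setminus\{o\}$. Conservation of current gives
\begin{equation}\label{current}
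\sum_{x\sim y,\ v_x\le t<v_y}(v_y-v_x)=\frac1R\qquad\text{for all }0\le t<1 .
\end{equation}
In particular $|v_x-v_y|\le1/R$ on every edge. Let
\[
N=\Big\lfloor\frac{c_1R}{2\log^2(2n)}\Big\rfloor\le\frac R2 ,
\]
and suppose for now that $N\ge2$. For $1\le j\le N$ put $\Omega_j=\{v<j/N\}$, so that $o\in\Omega_j\subset\Lambda$.

For $j<N$, let $\phi_j$ be the function that equals $0$ up to $(j+\frac12)/N$, equals $1$ from $(j+1)/N$ on, and is linear in between. Then $\phi_j(v)$ vanishes on $\Omega_j$ and on its neighbors, and it equals $1$ outside $\Omega_{j+1}$. By \eqref{current},
\[
\cE(\phi_j(v))\le2N\sum_{xy\in E}(v_y-v_x)\big(\phi_j(v_y)-\phi_j(v_x)\big)=\frac{2N}R\le\frac{c_1}{\log^2(2n)} .
\]
So Step 1 applies to each pair $\Omega_j\subset\Omega_{j+1}$, and
\[
\E D_o(\Lambda)\le\E D_o(\Omega_N)\le2^{1-N}.
\]
The bound $\E D_o(\Lambda)\le2^{1-N}$ is trivial for $N\le1$. This proves \eqref{main} with $c=\frac12c_1\log2$.
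\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
It suffices to show that
\begin{equation}\label{crit}
\sup_{\Lambda\ni o}\frac{R(o,\Lambda^c)}{\log^2(2|\Lambda|)}=\infty .
\end{equation}
Indeed, if $R(o,\Lambda^c)>d(o,x)$, then $x\in\Lambda$ and $R(x,\Lambda^c)\ge R(o,\Lambda^c)-d(o,x)$ by the triangle inequality for resistances. So \eqref{crit} and \eqref{main} give $\E D_x=0$ for every $x$.

(a) Apply the Nash-Williams inequality \cite[Chapter 2]{LP} to the cutsets $\partial B(x,k)$, and the Cauchy--Schwarz inequality on each block $2^{j-1}\le k<2^j$. This gives
\begin{equation}\label{NW}
R(x,B(x,2^m)^c)\ge\sum_{j=1}^m\frac{4^{j-1}}{\Delta\,|B(x,2^j)|}.
\end{equation}
Under (a) with $x=o$, the right side divided by $m^2$ tends to infinity, while $\log|B(o,2^m)|\lesssim m$. This proves \eqref{crit}.

(b) For $t\ge2$ put $s=1-1/t$ and $g_x=\sum_{n\ge0}s^nP^n(o,x)/\deg x$. Then
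\[
\sum_xg_x\deg x=t,\qquad(1-s)\sum_xg_x^2\deg x+s\,\cE(g)=g_o .
\]
The set $\Lambda=\{g>g_o/2\}$ has at most $2t/g_o\le2\Delta t$ elements. Testing with $v=\min\{1,(2-2g/g_o)_+\}$ gives
\[
R(o,\Lambda^c)\ge\frac{g_o^2}{4\cE(g)}\ge\frac{g_o}8\ge\frac1{32\Delta}\sum_{n\le t}P^n(o,o),
\]
and \eqref{crit} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The last assertion follows from \eqref{NW}. Put $m(r)=\sup_x\E D_x(B(x,r))$. By \eqref{main} and \eqref{unif}, $m(r)$ decays faster than any power of $r$. Fix $\ell$ with $\overline V(2\ell+2)\,m(\ell)\le1/2$. We now use a standard block argument.

Take $W=B(x,r)$ and $f=0$ in Lemma \ref{lem-rep}. Call an open edge \emph{positive} if $\sigma=1$ at its endpoints. Then $D_x(W)$ is the probability that a positive path joins $x$ to $W^c$.

If $B(y,\ell)\subset W$, let $\mathcal P_y$ be the event that a positive path joins $y$ to $B(y,\ell)^c$. For fixed marks, this event is increasing in $\sigma$ and decreasing in $\sigma'$. By the FKG inequality and Lemma \ref{lem-rep}(i), its conditional probability given the spins outside $B(y,\ell)$ is at most $D_y(B(y,\ell))$.

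Let $k=\lfloor r/(2\ell+2)\rfloor$, and suppose $k\ge1$. Given a positive path from $x$ to $W^c$, set $y_0=x$. Let $y_{i+1}$ be the vertex that follows the last visit of the path to $B(y_i,2\ell+1)$. The points $y_0,\dots,y_{k-1}$ are at mutual distances at least $2\ell+2$, with equality for consecutive points. Moreover $B(y_i,\ell)\subset W$, and every $\mathcal P_{y_i}$ occurs.

There are at most $\overline V(2\ell+2)^{k}$ such sequences. For each of them, the events $\mathcal P_{y_i}$ are conditionally independent given the spins outside the balls $B(y_i,\ell)$. The fields in these balls are independent as well. Hence
\[
\E D_x(W)\le\big(\overline V(2\ell+2)\,m(\ell)\big)^k\le2^{-k}.
\]
This is the claim, with $\gamma=(\log2)/(2\ell+2)$.
\end{proof}

\section{An example}\label{sec4}

We now show that \eqref{vol1} cannot be weakened.

Fix even integers $4\le w_1\le w_2\le\cdots$ with
\[
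n\le w_n,\qquad w_{n+1}\le2w_n,\qquad w_n\asymp n\log\log(n+16).
\]
By \cite{B}, there are $\kappa>0$ and cubic graphs $L_n$ on $w_n$ vertices with the following property: every set $A\subset L_n$ with $|A|\le w_n/2$ has at least $\kappa|A|$ boundary edges in $L_n$. For each $n$, choose a surjection $L_{n+1}\to L_n$ with fibers of size at most $2$, and join each vertex of $L_{n+1}$ to its image. Let $G$ be the resulting graph, and take $o\in L_1$.

\begin{theorem}\label{thm-ex}
The graph $G$ has degrees at most $6$, is recurrent, and satisfies $|B(o,r)|\asymp r^2\log\log r$. Let $J_{xy}=1$ on all edges, and let the $h_x$ be independent centered Gaussian variables of variance $\varepsilon^2$. There are $\varepsilon_0>0$ and $\beta_0<\infty$ such that, for $\varepsilon\le\varepsilon_0$ and $\beta_0\le\beta\le\infty$, almost surely
\[
\liminf_{r\to\infty}\frac1{|B(o,r)|}\sum_{x\in B(o,r)}D_x\ge\frac12 .
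\]
\end{theorem}

\begin{proof}
Put $G_n=L_1\cup\dots\cup L_n$ and $G_0=\emptyset$. The volume estimate follows from $G_{r-w_1}\subset B(o,r)\subset G_{r+1}$. Recurrence follows from the Nash-Williams inequality, since $\sum1/w_n=\infty$.

Below, $C$ denotes constants that depend only on $G$, and $\oplus$ denotes symmetric difference. We use two counting facts.
\begin{enumerate}
\item[(F1)] Given a finite set $Q$, there are at most $2^{|Q|+6m}$ sets of at most $m$ vertices all of whose components meet $Q$. Indeed, such a set is found by querying the vertices of $Q$, and then the neighbors of the vertices found so far.
\item[(F2)] There are at most $e^{2\sqrt m}$ sets of positive integers with sum at most $m$. Indeed, their number is at most $e^{tm}\prod_n(1+e^{-tn})\le e^{tm+1/t}$ for every $t>0$.
\end{enumerate}

\medskip
Step 1. \emph{Contours.} A contour is a finite nonempty connected set $A$ with connected complement. Let $\tilde A$ be the union of the layers $L_n$ with $|A\cap L_n|>w_n/2$. Let $T$ be the set of $n\ge1$ such that exactly one of $L_n,L_{n+1}$ lies in $\tilde A$. Thus $\tilde A=\bigoplus_{n\in T}G_n$. Expansion in each layer gives
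\begin{equation}\label{geom}
|A\oplus\tilde A|\le\kappa^{-1}|\partial A|,\qquad
\sum_{n\in T}w_{n+1}=|\partial\tilde A|\le|\partial A|+6|A\oplus\tilde A|\le C|\partial A| .
\end{equation}
Call $A$ \emph{small} if $\tilde A=\emptyset$, and \emph{large} otherwise. A small contour has $|\partial A|\ge\kappa|A|$.

For $M\ge16$, let $\mathcal C_M$ be the family of large contours with $|\partial A|\le M$. For $A\in\mathcal C_M$, \eqref{geom} gives $\max T\le CM/\log\log M$. Since $A$ is connected, it follows that
\begin{equation}\label{size}
A\subset G_{\lceil CM\rceil},\qquad|A|\le CM^2/\log\log M .
\end{equation}

Every component of $A\oplus\tilde A$ meets $Q=\bigcup_{n\in T}(L_n\cup L_{n+1})$. To see this, start from a vertex of $A\setminus\tilde A$ and follow a path in $A$ until just before it enters $\tilde A$. From a vertex of $\tilde A\setminus A$, follow a path in $A^c$ until just before it leaves $\tilde A$. Since $|Q|\le CM$, (F1), (F2) and \eqref{geom} give
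\begin{equation}\label{count}
|\mathcal C_M|\le e^{CM}.
\end{equation}

For an integer $s\ge1$, put $A^{(s)}=\bigoplus_{n\in T}G_{s\lfloor n/s\rfloor}$. By \eqref{geom}, $|A\oplus A^{(s)}|\le CsM$. The set $A^{(s)}$ is determined by a set of positive integers with sum at most $CM/s$. By (F2), it takes at most $\exp(C\sqrt{M/s})$ values.

Let $\mathcal N(\delta)$ be the covering number of $\mathcal C_M\cup\{\emptyset\}$ at radius $\delta$ in the metric $|A\oplus A'|^{1/2}$. We have shown that $\log\mathcal N(\delta)\le CM$ for all $\delta$, and that $\log\mathcal N(\delta)\le CM/\delta$ for $\delta\ge C\sqrt M$. By \eqref{size}, the diameter is at most $CM/\sqrt{\log\log M}$. Therefore
\begin{equation}\label{entropy}
\int_0^\infty\sqrt{\log\mathcal N(\delta)}\,d\delta\le CM .
\end{equation}

\medskip
Step 2. \emph{The Peierls bound.} Let $\Lambda=G_N$ and $\beta<\infty$. For a contour $A\subset\Lambda$, let $\Gamma_A$ be the event that every edge of $\partial A$ has spin $-1$ at its endpoint in $A$ and spin $1$ at its other endpoint. Under $\mu^+_{\Lambda,h}$, if $\sigma_x=-1$ then $\Gamma_A$ occurs for some contour $A\ni x$. Indeed, $G$ has one end, so we may take the minus cluster of $x$ together with the finite components of its complement.

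Let $h^A$ be $h$ with its signs reversed on $A$, and set $X_A=\beta^{-1}\log(Z^+_\Lambda(h^A)/Z^+_\Lambda(h))$. As in \cite{DZ}, reversing both the spins and the field in $A$ gives
\begin{equation}\label{peierls}
\mu^+_{\Lambda,h}(\Gamma_A)\le e^{-2\beta|\partial A|+\beta X_A}.
\end{equation}

\emph{Large contours.} By the symmetry of the field, $X_A-X_{A'}$ has the law of $X_{A\oplus A'}$. Given the field outside $A\oplus A'$, the latter is an odd function of the remaining coordinates, with partial derivatives bounded by $2$. Gaussian concentration yields
\[
\Pp(|X_A-X_{A'}|\ge t)\le2\exp\Big(-\frac{t^2}{8\varepsilon^2|A\oplus A'|}\Big).
\]
We apply Dudley's inequality in its tail form \cite[Theorem 8.1.6]{V}. For a process with such increments, it states that with probability at least $1-2e^{-z^2}$ the oscillation is at most
\[
C\varepsilon\Big(\int_0^\infty\sqrt{\log\mathcal N(\delta)}\,d\delta+z\cdot\mathrm{diam}\Big).
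\]
Take $z^2=2\log\log M$ and use \eqref{entropy} and $X_\emptyset=0$. If $\varepsilon_0$ is small, we obtain
\[
\Pp\Big(\max_{A\in\mathcal C_M}X_A>M/2\Big)\le\frac2{\log^2M}.
\]
Now let $M=2^{i+1}$, and sum over $i\ge j$, where $j\ge3$. With probability at least $1-C/j$, every large contour with $|\partial A|>2^j$ has $X_A\le|\partial A|$. On this event, \eqref{count} and \eqref{peierls} give
\begin{equation}\label{large}
\sum_{A\text{ large},\ |\partial A|>2^j}\mu^+_{\Lambda,h}(\Gamma_A)\le\sum_{i\ge j}e^{C2^{i+1}-\beta2^i}\le\frac18 ,
\end{equation}
provided that $\beta_0$ is large.

\emph{Small contours.} Here we use $X_A\le2\sum_{y\in A}|h_y|$ and $|\partial A|\ge\kappa|A|$. A probability is at most $1$, so for $\beta\ge\beta_0$ the bound \eqref{peierls} implies
\[
\mu^+_{\Lambda,h}(\Gamma_A)\le Y_A:=\prod_{y\in A}e^{-2\beta_0(\kappa-|h_y|)} .
\]
Let $Y_x$ be the sum of $Y_A$ over all finite connected sets $A\ni x$. Taking first $\beta_0$ large and then $\varepsilon_0$ small, we ensure by (F1) that
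\[
\sum_{A\ni x\text{ connected},\ |A|=m}\|Y_A\|_{L^2}\le100^{-m}\qquad\text{for all }m\ge1 .
\]
Then $\E Y_x\le1/99$. Since $Y_A$ and $Y_{A'}$ are independent for disjoint sets, we also have $|\mathrm{Cov}(Y_x,Y_y)|\le C\,10^{-d(x,y)}$. Spheres of radius $k$ have at most $6^k$ vertices, so the variance of $\sum_{x\in B(o,r)}Y_x$ is at most $C|B(o,r)|$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{small}
\sum_{x\in B(o,r)}Y_x\le\tfrac18|B(o,r)|\qquad\text{for all large }r .
\end{equation}

\medskip
Step 3. \emph{Conclusion.} By \eqref{size}, the large contours with $|\partial A|\le2^j$ lie in a finite set $K_j$ that does not depend on $\Lambda$. By Step 2, with probability at least $1-C/j$,
\begin{equation}\label{final}
\mu^+_{\Lambda,h}(\sigma_x=-1)\le Y_x+\tfrac18\qquad\text{for all }x\notin K_j .
\end{equation}
Neither $Y_x$ nor this probability bound depends on $\beta\ge\beta_0$, so the statement extends to $\beta=\infty$.

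The left side of \eqref{final} increases with $\Lambda$. So \eqref{final} holds with probability at least $1-C/j$ for the limit $\mu^+_h$ as $\Lambda\uparrow V$. Let $j\to\infty$ and use \eqref{small}. Almost surely, the average of $\mu^+_h(\sigma_x=-1)$ over $B(o,r)$ has upper limit at most $1/4$. By symmetry, the same holds for $\mu^-_h(\sigma_x=1)$. Since
\[
D_x=1-\mu^+_h(\sigma_x=-1)-\mu^-_h(\sigma_x=1),
\]
the theorem follows.
\end{proof}

\end{document}
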